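\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,hmargin=2.7cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\CalL}{\mathcal L}
\newcommand{\CalN}{\mathcal N}
\newcommand{\CalO}{\mathcal O}
\newcommand{\CalJ}{\mathcal J}
\newcommand{\CalS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

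\title[Wavelets and the Calder\'on condition for arbitrary dilations]
{Existence of orthonormal wavelets and the Calder\'on condition for arbitrary dilations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs of an invertible matrix and a lattice in $\R^d$ for which an orthonormal wavelet exists. The criterion combines a lattice point count with a divisibility condition on a subgroup of the dual lattice. We also characterize the pairs for which the Walnut--Daubechies representation of the frame operator, and with it the Calder\'on formula, holds for every orthonormal wavelet. For rational dilations both results extend to frames; in particular, a wavelet frame exists precisely when an orthonormal wavelet does.
\end{abstract}

\maketitle

\section{Introduction}

Fix a matrix $A\in\mathrm{GL}(d,\R)$ and a full-rank lattice $\Gamma\subset\R^d$ of covolume $|\Gamma|$. Finitely many functions $\psi^1,\dots,\psi^L\in L^2(\R^d)$ generate the \emph{wavelet system}
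\begin{equation}\label{eq:system}
\big(|\det A|^{j/2}\,\psi^l(A^j\cdot-\gamma)\big)_{j\in\Z,\ \gamma\in\Gamma,\ 1\le l\le L}.
\end{equation}
Its \emph{frame operator} is $Sf=\sum_g\langle f\mid g\rangle g$, where $g$ runs through \eqref{eq:system}. The system is a \emph{frame} with bounds $0<c_-\le c_+$ if $c_-I\le S\le c_+I$, and a \emph{Bessel system} if the upper bound holds. If $L=1$ and \eqref{eq:system} is an orthonormal basis, then $\psi^1$ is an \emph{orthonormal wavelet} for $(A,\Gamma)$.

The operator $S$ is best studied in the Fourier domain. Put $B=A^t$, let $\Lambda$ be the dual lattice of $\Gamma$, and write $\Lambda_j=B^j\Lambda$. With
\begin{equation}\label{eq:talpha}
t_\alpha(\xi)=\frac1{|\Gamma|}\sum_{j:\ \alpha\in\Lambda_j}\ \sum_{l=1}^L
\overline{\widehat{\psi^l}(B^{-j}\xi)}\;\widehat{\psi^l}\big(B^{-j}(\xi+\alpha)\big),
\qquad \alpha\in\bigcup_{j\in\Z}\Lambda_j,
\end{equation}
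a formal computation gives the \emph{Walnut--Daubechies representation}
\begin{equation}\label{eq:walnut}
\widehat{Sf}(\xi)=\sum_\alpha t_\alpha(\xi-\alpha)\,\widehat f(\xi-\alpha).
\end{equation}
It suggests that every frame satisfies the \emph{Calder\'on condition}
\begin{equation}\label{eq:calderon}
c_-\le t_0\le c_+\qquad\text{a.e.},
\end{equation}
and that $t_\alpha=\delta_{\alpha,0}$ for every orthonormal basis.

The classical frame criteria start from \eqref{eq:calderon} and treat $S$ as a perturbation of the multiplier $t_0$ \cite[Chapter 3]{Dau}. So does the criterion of Romero, van Velthoven and Voigtlaender \cite{RVV}, which inverts frame operators on Besov-type spaces and takes the Calder\'on condition as a standing hypothesis. This article concerns the two questions that come before any such criterion. For which pairs $(A,\Gamma)$ is \eqref{eq:calderon} necessary? And for which pairs do wavelet expansions exist at all?

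\subsection{Local integrability}
The computation behind \eqref{eq:walnut} interchanges a sum over scales with an average over translations. It is justified under a \emph{local integrability condition} \cite{HLW}, which is automatic when $A$ is expansive. For $|\det A|\neq1$ it is also automatic for almost every lattice, as Bownik and Lemvig \cite{BL} showed. They conjectured that the Calder\'on formula $t_0=1$ holds for all orthonormal wavelets, whatever the pair $(A,\Gamma)$; see also \cite{BR20}.

\subsection{The existence problem}
The problem of describing the pairs $(A,\Gamma)$ that admit an orthonormal wavelet goes back to Wang \cite{Wang} and Speegle \cite{Spe}. The standard source of examples is a \emph{wavelet set} for $(B,\Lambda)$, that is, a measurable set $E$ such that both $(B^jE)_{j\in\Z}$ and $(E+\lambda)_{\lambda\in\Lambda}$ tile $\R^d$. In that case $\widehat\psi=|\Gamma|^{1/2}\one_E$ defines an orthonormal wavelet. Wavelet sets exist for all expansive matrices \cite{DLS}. The pairs that admit one were determined by Ionascu and Wang \cite{IW} in the plane, and by Bownik and Speegle \cite{BS} in all dimensions.

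This would settle the existence problem if every pair with an orthonormal wavelet had a wavelet set. However, van Velthoven and Voigtlaender \cite{VV} recently constructed orthonormal wavelets for $\Gamma=\Z^2$ and $A=\operatorname{diag}(2a,1/2)$, $a\ge1$. These pairs have no wavelet set, and their wavelets violate the Calder\'on formula. Both questions above therefore need a new answer.

\subsection{Overview of the results}
For a discrete subgroup $\Delta\subset\R^d$, let
\[
N(\Delta)=\#\{\alpha\in\Delta:|\alpha|<1\}.
\]

\begin{definition}\label{def:admissible}
A \emph{nested pair} $(k,\Lambda')$ consists of an integer $k\neq0$ and a subgroup $\Lambda'\subset\Lambda$, of any rank, such that $\Lambda'\subset B^k\Lambda'$. Its \emph{index} is $q=[B^k\Lambda':\Lambda']\in\N$. The pair is \emph{admissible} if
\begin{equation}\label{eq:admissible}
q\,|\det A|^k>1\qquad\text{and}\qquad\sum_{n=1}^\infty\frac{q^n}{N(B^{kn}\Lambda)}=\infty .
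\end{equation}
\end{definition}

We call $A$ \emph{rational} if its matrix in a basis of $\Gamma$ has rational entries. Our main result solves the existence problem. It is proved, together with Theorem~\ref{thm:calderon}, in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:existence}
For every $A\in\mathrm{GL}(d,\R)$ and every full-rank lattice $\Gamma\subset\R^d$, the following are equivalent.
\begin{enumerate}
\item[(i)] There is an orthonormal wavelet for $(A,\Gamma)$.
\item[(ii)] Some system \eqref{eq:system}, with finitely many generators, is an orthonormal basis.
\item[(iii)] There is an admissible pair.
\end{enumerate}
If $A$ is rational, these are also equivalent to:
\begin{enumerate}
\item[(iv)] Some system \eqref{eq:system} is a frame.
\end{enumerate}
\end{theorem}

By the theorem of Bownik and Speegle, an admissible pair of index $1$ exists exactly when a wavelet set does. The pairs of larger index account for every failure of the Calder\'on formula.

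\begin{theorem}\label{thm:calderon}
Let $A\in\mathrm{GL}(d,\R)$, and let $\Gamma\subset\R^d$ be a full-rank lattice.
\begin{enumerate}
\item[(a)] Suppose that no admissible pair has index $q\ge2$. Then every orthonormal basis \eqref{eq:system} satisfies $t_\alpha=\delta_{\alpha,0}$ a.e.\ for all $\alpha$. If, in addition, $A$ is rational, then every frame \eqref{eq:system} with bounds $c_-,c_+$ satisfies \eqref{eq:calderon}.
\item[(b)] Suppose that some admissible pair has index $q\ge2$. Then there is an orthonormal wavelet with $\operatorname{ess\,inf}t_0=0$.
\end{enumerate}
\end{theorem}

In case (b), the frame operator is the identity, and yet the diagonal term of \eqref{eq:walnut} is not invertible. The generators are only assumed to lie in $L^2$ in both theorems.

The criterion is arithmetic. For example, if $\Gamma=\Z^2$ and $A=\operatorname{diag}(a,1/b)$ with $a,b>1$, then an orthonormal wavelet exists if and only if some positive power of $a$ or of $b$ is an integer. Thus $\operatorname{diag}(2,2/3)$ and $\operatorname{diag}(\pi,1/\sqrt2)$ admit orthonormal wavelets, while $\operatorname{diag}(5/2,2/3)$ does not even admit a frame. Section~\ref{sec:examples} makes the criterion explicit for all planar pairs and for diagonal matrices on $\Z^d$.

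\subsection{Related work}
\mbox{}\medskip

\noindent\emph{Bases that violate the Calder\'on formula.}
Bownik and Rzeszotnik \cite{BR04} obtained such bases among generalized shift-invariant systems, by splitting $\Z$ into arithmetic progressions of total density less than one. The wavelets of \cite{VV} are the closest predecessors of our construction, and correspond to $k=1$ and $\Lambda'=\{0\}\times\Z$. Section~\ref{sec:construction} extends the mechanism of these examples to all admissible pairs. It also discards small overlaps in the manner of the wavelet set constructions in \cite{IW,BS}. The main new point is the converse: there is no other mechanism.

\medskip\noindent\emph{Translational averaging.}
The use of almost periodic functions to derive $t_\alpha=\delta_{\alpha,0}$ is due to Laugesen \cite{Lau}; see also \cite{HLW}. F\"uhr and Lemvig \cite{FL} developed it further, including the use of the Bohr compactification and the case of independent lattices. Enstad and van Velthoven \cite{EV} prove the Calder\'on formula for arbitrary pairs under an additional condition on the wavelet. Theorem~\ref{thm:calderon} instead places a condition on the pair, and this condition is necessary and sufficient.

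\medskip\noindent\emph{Irrational dilations.}
If $\Lambda\cap\Lambda_j=\{0\}$ for all $j\ne0$, then orthogonality forces different scales to have disjoint frequency supports; see Chui and Shi \cite{CS} for $d=1$. Lemma~\ref{lem:hull} is the general form of this observation. Since it depends on orthogonality, our results do not decide the existence of frames when $A$ is not rational.

\subsection{Technical overview and organization}
The energy of a translate of $f$ at scale $j$ extends to a continuous function $w_j$ on a compactification $G$ of $\R^d$. For an orthonormal basis, $\sum_jw_j=\|f\|^2$ on a dense subset of $G$. The Calder\'on formula says that this identity holds almost everywhere. To pass from one to the other, we split the scales into finitely many one-sided progressions. Using orthogonality, Schmidt's theorem on linear recurrences and Krull's intersection theorem, we control the tail of each progression along a subgroup of $G$. These subgroups differ, so no single average controls all tails. An induction over sets of progressions combines them.

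Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:arithmetic} studies the intersections of the lattices $\Lambda_j$. The group $G$ is introduced in Section~\ref{sec:compact}. Section~\ref{sec:validity} proves the Calder\'on condition, and Section~\ref{sec:construction} constructs the wavelets. Section~\ref{sec:final} derives the main theorems and gives examples. Two proofs are postponed to the appendices.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{General notation}
We write $U_R$ for the open ball of radius $R$ about $0$, and $|K|$ for the Lebesgue measure of $K$. The notation $a\lesssim b$ means $a\le Cb$ with a constant independent of the running indices, and $a\asymp b$ means $a\lesssim b\lesssim a$. We use $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\,dx$ and $M_xf(\xi)=e^{2\pi ix\cdot\xi}f(\xi)$. The dual of a lattice $\Delta$ is $\Delta^*$, and $\Lambda_\Q$ is the rational span of $\Lambda$. Thus $A$ is rational if and only if $B\Lambda_\Q=\Lambda_\Q$.

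If $B$ has an eigenvalue of modulus $b\ne1$, a left eigenvector gives a nonzero $\R$-linear map $\ell:\R^d\to\CC$ with
\begin{equation}\label{eq:ell}
|\ell(B\xi)|=b\,|\ell(\xi)|.
\end{equation}
We then fix $\ell$ and put $\CalO=\R^d\setminus\ker\ell$. For compact $K\subset\CalO$, the sets $B^jK$, $j\in\Z$, have bounded overlap. If there is no such eigenvalue, we put $\CalO=\R^d$.

\subsection{The frame operator at a single scale}
For a discrete subgroup $\Delta\subset\R^d$, let
\[
[f,g]_\Delta(\xi)=\sum_{\alpha\in\Delta}f(\xi+\alpha)\overline{g(\xi+\alpha)}.
\]
Given a Bessel system \eqref{eq:system}, put $\varphi^l=|\Gamma|^{-1/2}\widehat{\psi^l}$ and $\varphi_j^l=\varphi^l\circ B^{-j}$. We abbreviate $|\varphi_j|^2=\sum_l|\varphi^l_j|^2$ and $|\varphi|=|\varphi_0|$, so that $t_0=\sum_j|\varphi_j|^2$. Let $P_j$ be the frame operator of the Fourier transforms of the elements of scale $j$. Parseval's identity on $\R^d/\Lambda_j$ gives
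\begin{equation}\label{eq:Pj}
\langle P_jf\mid f\rangle=\sum_{l=1}^L\int_{\R^d/\Lambda_j}\big|[f,\varphi_j^l]_{\Lambda_j}\big|^2\,d\xi .
\end{equation}
Hence $P_j$ commutes with $M_\gamma$ for $\gamma\in\Lambda_j^*$, and $[\varphi^l_j,\varphi^l_j]_{\Lambda_j}\le c_+$ a.e.

A single function $\psi$ is an orthonormal wavelet if and only if $[\varphi,\varphi]_\Lambda=1$ a.e.\ and $L^2(\R^d)$ is the orthogonal sum of the spaces $\{f\circ B^{-j}:f\in W\}$, $j\in\Z$, where
\begin{equation}\label{eq:W}
W=\{m\varphi\in L^2(\R^d): m\text{ is measurable and $\Lambda$-periodic}\}.
\end{equation}

\subsection{Counting lattice points}

\begin{lemma}\label{lem:count}
Let $\Delta\subset\R^d$ be a discrete subgroup.
\begin{enumerate}
\item[(i)] $\#(\Delta\cap U_R)\le C\,N(\Delta)$, where $C$ depends only on $d$ and $R$.
\item[(ii)] If $F\ge0$ and $\sum_{\alpha\in\Delta}F(\cdot+\alpha)\le1$ a.e., then $\int_KF\le|K+U_1|/N(\Delta)$ for every measurable set $K$.
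\end{enumerate}
\end{lemma}

\begin{proof}
An open ball of radius $1/2$ contains at most $N(\Delta)$ points of $\Delta$, which gives (i). For (ii),
\[
N(\Delta)\int_KF\le\sum_{\alpha\in\Delta}\int F(\xi)\one_{K+U_1}(\xi-\alpha)\,d\xi\le|K+U_1|.\qedhere
\]
\end{proof}

Let $(k,\Lambda')$ be a nested pair of index $q$. Put $T=B^k$, and let $V$ be the real span of $\Lambda'$. Then $TV=V$ and $|\det(T|_V)|=1/q$. Let $\pi$ be the orthogonal projection onto $V^\perp$, and define $\bar T$ on $V^\perp$ by $\bar T\pi=\pi T$. Then $\bar\Lambda=\pi\Lambda$ is a lattice in $V^\perp$, and $|\det\bar T|=q|\det T|$.

\begin{lemma}\label{lem:quotient}
For fixed $R>0$ and all $n\ge0$,
\[
\#(T^n\Lambda\cap V\cap U_R)\lesssim q^n
\qquad\text{and}\qquad
N(T^n\Lambda)\asymp q^nN(\bar T^n\bar\Lambda).
\]
\end{lemma}

\begin{proof}
Each fibre of $\pi:T^n\Lambda\to\bar T^n\bar\Lambda$ is a union of $[\Lambda\cap V:\Lambda']\,q^n$ cosets of $\Lambda'$. Every coset of $\Lambda'$ has a bounded number of points in $U_R$, which gives both upper bounds. Since $\Lambda'$ is a lattice in $V$, there is $R_0$ such that every coset of $\Lambda'$ in $\pi^{-1}(U_1)$ meets $U_{R_0}$. The lower bound now follows from Lemma~\ref{lem:count}(i).
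\end{proof}

\subsection{Wavelet sets}

\begin{theorem}[Bownik--Speegle \cite{BS}]\label{thm:BS}
Let $T$ be an automorphism of a Euclidean space with $|\det T|>1$, and let $\Delta$ be a full-rank lattice in that space. A wavelet set for $(T,\Delta)$ exists if and only if $\sum_{n\ge1}1/N(T^n\Delta)=\infty$.
\end{theorem}

By Lemma~\ref{lem:quotient}, a nested pair is therefore admissible exactly when $|\det\bar T|>1$ and $(\bar T,\bar\Lambda)$ has a wavelet set.

The determinant assertion in the next lemma is well known \cite{LWWW}.

\begin{lemma}\label{lem:calderon-set}
If a Bessel system \eqref{eq:system} satisfies \eqref{eq:calderon}, then $|\det A|\ne1$, and one of the pairs $(\pm1,\{0\})$ is admissible.
\end{lemma}

\begin{proof}
If $|\det B|=1$, a change of variables in each term of $t_0$ gives, for every $\rho>0$,
\[
c_-\|\varphi\|_2^2\le\int|\varphi(\xi)|^2t_0(\rho\xi)\,d\xi=\int t_0(\eta)|\varphi(\rho\eta)|^2\,d\eta\le c_+\rho^{-d}\|\varphi\|_2^2 .
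\]
This is impossible for large $\rho$. Replacing $A$ by $A^{-1}$ if necessary, assume $|\det B|>1$. Put
\[
a_j(R)=|U_R|^{-1}\int_{U_R}|\varphi_j|^2,\qquad R\ge1.
\]
Then $a_j(R)\le|U_R|^{-1}|\det B|^j\|\varphi\|_2^2$, and $a_j(R)\lesssim1/N(\Lambda_j)$ by Lemma~\ref{lem:count}(ii). If $\sum_{j\ge1}1/N(\Lambda_j)$ were finite, dominated convergence would give $\sum_{j\in\Z}a_j(R)\to0$ as $R\to\infty$. But this sum is at least $c_-$.
\end{proof}

\section{Intersections of dilated lattices}\label{sec:arithmetic}

This section singles out the two nested pairs that govern the limits $j\to\pm\infty$. The proof of the first result is given in Appendix~\ref{app:recurrence}.

\begin{proposition}\label{prop:recurrence}
There are $k_0,C_0\in\N$ such that, for every $\lambda\in\Lambda_\Q$, the set $\{n\in\Z:B^{k_0n}\lambda\in\Lambda_\Q\}$ either equals $\Z$ or has at most $C_0$ elements.
\end{proposition}

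We fix such a $k_0$, taking $k_0=1$ if $A$ is rational. The rational vector space
\[
X=\{\lambda\in\Lambda_\Q:B^{k_0n}\lambda\in\Lambda_\Q\text{ for all }n\in\Z\}
\]
satisfies $B^{k_0}X=X$. For $k\in\{k_0,-k_0\}$ and $T=B^k$, define the groups
\[
\CalN_k=\sum_{n\ge0}T^n(\Lambda\cap X)\subset X,
\qquad
\CalN_k^\infty=\bigcap_{n\ge0}T^n\CalN_k ,
\]
and let $V_k$ be the real span of $\CalN_k^\infty$.

\begin{lemma}\label{lem:krull}
For $k=\pm k_0$ there is a nested pair $(k,\Lambda')$ such that $\Lambda'$ spans $V_k$.
\end{lemma}

\begin{proof}
The group $\CalN_k$ is a finitely generated module over the Noetherian ring $\Z[x]$, with $x$ acting as $T$. By Krull's intersection theorem \cite[Theorem 10.17]{AM}, the submodule $\bigcap_nx^n\CalN_k$ is annihilated by $1-xp(x)$ for some $p\in\Z[x]$. Moreover, $T\CalN_k^\infty=\CalN_k^\infty$. Hence $T$ maps $V_k\cap\Lambda_\Q$ onto itself, and $T^{-1}|_{V_k}$ is a root of a monic integer polynomial.

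It follows that $\Lambda''=\sum_{n\ge0}T^{-n}(\Lambda\cap V_k)$ is a finitely generated subgroup of $\Lambda_\Q$. It spans $V_k$ and satisfies $T^{-1}\Lambda''\subset\Lambda''$. Take $\Lambda'=M\Lambda''$, where $M\in\N$ is such that $M\Lambda''\subset\Lambda$.
\end{proof}

The last lemma of this section is needed only for frames.

\begin{lemma}\label{lem:overlap}
If $A$ is rational, then $\CalN_1\cap\CalN_{-1}$ is a full-rank lattice.
\end{lemma}

\begin{proof}
The Laurent polynomials with coefficients in $\Lambda$ form a Noetherian $\Z[x,x^{-1}]$-module. The kernel of $\mathrm{ev}:\sum_n\lambda_nx^n\mapsto\sum_nB^n\lambda_n$ is therefore generated by finitely many elements. We may assume that their exponents lie in an interval $[0,D]$.

Let $\alpha\in\CalN_1\cap\CalN_{-1}$. Write $\alpha=\mathrm{ev}(p_+)=\mathrm{ev}(p_-)$, where $p_+$ has only nonnegative and $p_-$ only nonpositive exponents. Then $p_+-p_-$ is an integer combination of generators multiplied by powers $x^n$. Collect the terms with $n\ge0$ in $\rho_+$ and the others in $\rho_-$. The exponents of $p_+-\rho_+=p_-+\rho_-$ lie in $[0,D]$. Thus
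\[
\Lambda\subset\CalN_1\cap\CalN_{-1}\subset\Lambda_0+\dots+\Lambda_D,
\]
and the right-hand side is a lattice because $A$ is rational.
\end{proof}

\section{The frame operator on a compactification}\label{sec:compact}

Throughout this section, \eqref{eq:system} is a Bessel system.

\subsection{Twisted frame operators}
Let $\CalL=\sum_{j\in\Z}\Lambda_j$, regarded as a countable discrete group. Its dual group $G$ is compact and metrizable. We write it multiplicatively, and give all its closed subgroups their Haar probability measures. The homomorphism
\[
\iota:\R^d\to G,\qquad\iota(x)(\alpha)=e^{2\pi ix\cdot\alpha},
\]
has dense range, since the annihilator of the range is trivial.

For $\theta\in G$ and $j\in\Z$, choose $x\in\R^d$ with $\iota(x)=\theta$ on $\Lambda_j$, and set
\[
P_j^\theta=M_x^{-1}P_jM_x .
\]
The point $x$ is unique modulo $\Lambda_j^*$, and its class depends continuously on $\theta$. Hence $P_j^\theta$ is well defined and strongly continuous in $\theta$. The bound $\sum_jP_j^\theta\le c_+I$ holds for $\theta\in\iota(\R^d)$. By density it holds for all finite partial sums at every $\theta$, and hence for the full sum. In particular, if \eqref{eq:system} is an orthonormal basis, then the $P_j^\theta$ are mutually orthogonal projections for every $\theta\in G$.

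For a compact set $K\subset\CalO$, put $w_j(\theta)=\langle P_j^\theta\one_K\mid\one_K\rangle\ge0$. Expanding the square in \eqref{eq:Pj} gives
\begin{equation}\label{eq:wj}
w_j(\theta)=\sum_{\alpha\in\Lambda_j}c_{j,\alpha}\,\theta(\alpha),
\qquad
c_{j,\alpha}=\sum_{l=1}^L\int_{K\cap(K-\alpha)}\varphi^l_j(\xi)\overline{\varphi^l_j(\xi+\alpha)}\,d\xi .
\end{equation}
Here $c_{j,\alpha}=0$ unless $\alpha\in K-K$, and $|c_{j,\alpha}|\le c_{j,0}=\int_K|\varphi_j|^2$. Consequently,
\begin{equation}\label{eq:mean}
\int_Kt_0=\int_G\sum_{j\in\Z}w_j(\theta)\,d\theta\le c_+|K|.
\end{equation}
This is the upper Calder\'on bound. It also shows that the series \eqref{eq:talpha} converge absolutely almost everywhere.

\subsection{Averages along subgroups}
We partition $\Z$ into the $2k_0$ \emph{rays}
\[
\{r+k_0n:n\ge0\},\qquad\{r-k_0n:n\ge1\},\qquad0\le r<k_0 .
\]
For a ray $J$ with elements $r+kn$, where $k=\pm k_0$, let $G_J\subset G$ be the annihilator of $\CalL\cap B^rV_k$.

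\begin{lemma}\label{lem:summable}
Suppose that no admissible pair has index $q\ge2$. Then, for every ray $J$,
\begin{equation}\label{eq:summable}
\sum_{j\in J}\ \sup_{\theta\in G}\int_{G_J}w_j(\theta u)\,du<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $j=r+kn\in J$ and $T=B^k$, and let $q$ be the index of the pair from Lemma~\ref{lem:krull}. Integration over $G_J$ retains exactly the terms of \eqref{eq:wj} with
\[
\alpha\in\Lambda_j\cap B^rV_k=B^r(T^n\Lambda\cap V_k).
\]
By Lemma~\ref{lem:quotient}, the $j$-th term of \eqref{eq:summable} is therefore $\lesssim q^nc_{j,0}$. By hypothesis, one of three cases occurs.

If $q=1$, the series converges by \eqref{eq:mean}.

If $\sum_nq^n/N(T^n\Lambda)<\infty$, it converges because Lemma~\ref{lem:count} gives
\[
c_{j,0}\lesssim1/N(B^rT^n\Lambda)\lesssim1/N(T^n\Lambda).
\]

If $q\ge2$ and $q|\det T|\le1$, then
\[
q^nc_{j,0}=|\det B|^r\,(q|\det T|)^n\int_{B^{-j}K}|\varphi|^2\lesssim\int_{B^{-j}K}|\varphi|^2 .
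\]
In this case $|\det B|\ne1$, so the sets $B^{-j}K$ have bounded overlap, and the series converges.
\end{proof}

\subsection{From a dense set to a set of full measure}
The next result replaces local integrability. It is proved in Appendix~\ref{app:averaging}.

\begin{proposition}\label{prop:averaging}
Let $G$ be a compact metrizable abelian group, and let $c\ge0$. Let $(w_j)_{j\in\Z}$ be continuous nonnegative functions on $G$ such that $z=c-\sum_jw_j$ is nonnegative and vanishes on a dense set. Let $\CalJ$ be a finite partition of $\Z$. For $J\in\CalJ$, put
\[
\tau_J(\theta)=\inf_{n\in\N}\ \inf_{O}\ \sup_{\theta'\in O}\ \sum_{j\in J,\ |j|\ge n}w_j(\theta'),
\]
where $O$ runs through the open neighborhoods of $\theta$. Suppose that each $J\in\CalJ$ has a closed subgroup $G_J\subset G$ that satisfies \eqref{eq:summable} and
\begin{equation}\label{eq:tail}
\tau_J(\theta u)\le z(\theta)\qquad\text{for all }\theta\in G,\ u\in G_J .
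\end{equation}
Then $z=0$ almost everywhere.
\end{proposition}

\section{Validity of the Calder\'on condition}\label{sec:validity}

\subsection{Orthonormal bases}
In this subsection, \eqref{eq:system} is an orthonormal basis. We apply Proposition~\ref{prop:averaging} to the functions \eqref{eq:wj}, with $c=|K|$ and the partition into rays. Then $z(\theta)$ is the squared distance from $\one_K$ to the closed span of the ranges of the projections $P_j^\theta$. It vanishes on $\iota(\R^d)$. The task is to verify \eqref{eq:tail}.

\begin{lemma}\label{lem:hull}
Let $i\ne j$ and $\theta,v\in G$, and let $g$ be in the range of $P_i^\theta$. If $m\in L^\infty(\R^d)$ satisfies $m(\cdot+\alpha)=\overline{v(\alpha)}\,m$ for all $\alpha\in\Lambda_i\cap\Lambda_j$, then $P_j^{\theta v}(mg)=0$.
\end{lemma}

\begin{proof}
Put $\Delta=\Lambda_i\cap\Lambda_j$, and choose $y$ with $\iota(y)=v$ on $\Lambda_j$. Then $P_j^{\theta v}=M_y^{-1}P_j^\theta M_y$, and $M_ym$ is $\Delta$-periodic. So we may assume that $v=1$.

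Let $h$ be in the range of $P_j^\theta$. For $\gamma\in\Lambda_i^*$ and $\gamma'\in\Lambda_j^*$,
\[
\langle M_{\gamma+\gamma'}g\mid h\rangle=\langle M_\gamma g\mid M_{-\gamma'}h\rangle=0 .
\]
The group $\Lambda_i^*+\Lambda_j^*$ is dense in the annihilator of $\Delta$ in $\R^d$, which is the dual of $\R^d/\Delta$. Hence the Fourier transform of $[g,h]_\Delta\in L^1(\R^d/\Delta)$ vanishes. Thus $[g,h]_\Delta=0$, and $\langle mg\mid h\rangle=\int_{\R^d/\Delta}m\,[g,h]_\Delta=0$.
\end{proof}

\begin{proposition}\label{prop:tail}
Condition \eqref{eq:tail} holds for every ray $J$.
\end{proposition}

\begin{proof}
Write the elements of $J$ as $j_n=r+kn$, and put $T=B^k$. Fix $\theta\in G$ and $u\in G_J$.

\step1 \emph{Reduction to a single scale.}
For $\nu\in\N$ and $v\in G$, the operator $Q_\nu^v=\sum_{n\ge\nu}P_{j_n}^{\theta v}$ is an orthogonal projection. Define
\[
p(g)=\inf_{\nu\in\N}\ \inf_{O\ni u}\ \sup_{v\in O}\|Q_\nu^vg\|_2 .
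\]
The supremum decreases as $\nu$ grows and $O$ shrinks. Hence $p$ is a seminorm on $L^2(\R^d)$. It satisfies $p\le\|\cdot\|_2$ and $\tau_J(\theta u)=p(\one_K)^2$. By the description of $z(\theta)$ as a squared distance, it suffices to show that $p(g)=0$ whenever $g$ lies in the range of some $P_i^\theta$. Fix such $i$ and $g$.

\step2 \emph{Subgroups of $\Lambda_i$.}
Put
\[
\Delta_n=\Lambda_i\cap\Lambda_{j_n},\qquad R=\Lambda_i\cap B^rX,\qquad R_\nu=\Lambda_i\cap B^rT^\nu\CalN_k\subset R .
\]
The groups $R_\nu$ decrease to $R_\infty=\Lambda_i\cap B^r\CalN_k^\infty$, and $u=1$ on $R_\infty$. For $n\ge\nu$ we have $\Delta_n\cap R=\Lambda_i\cap B^rT^n(\Lambda\cap X)\subset R_\nu$. Therefore
\begin{equation}\label{eq:sporadic}
(\Delta_n+R_\nu)\setminus R_\nu\subset Z_n:=(\Delta_n+R)\setminus R,\qquad n\ge\nu .
\end{equation}

Each $\lambda\in\Lambda_i$ belongs to at most $C_0$ of the sets $Z_n$. Indeed, $\lambda\in Z_n$ implies
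\[
T^{-n}B^{-r}\lambda\in(\Lambda+X)\setminus X\subset\Lambda_\Q\setminus X .
\]
Proposition~\ref{prop:recurrence}, applied to one of these vectors, gives the bound.

\step3 \emph{The estimate.}
Let $D$ be a fundamental domain of $\Lambda_i$. For $\lambda\in\Lambda_i$, $F\subset\Lambda_i$ and $v\in G$, put
\[
g_\lambda=\one_{D+\lambda}\,g,\qquad g_F^v=\sum_{\lambda\in F}\overline{v(\lambda)}\,g_\lambda .
\]
Splitting $\Lambda_i$ into cosets of $R_\infty$ expresses $g$ as an $L^2$-convergent sum of functions of the form $h=\sum_{\lambda\in R_\infty}g_\lambda$, for various translates of $D$. So it suffices to prove $p(h)=0$.

Let $\nu$ be so large that $j_n\ne i$ for all $n\ge\nu$. Since $\Delta_n+R_\nu$ is a group containing $\Delta_n$, Lemma~\ref{lem:hull} shows that $P_{j_n}^{\theta v}g^v_{\Delta_n+R_\nu}=0$. By \eqref{eq:sporadic},
\[
\big\|P_{j_n}^{\theta v}g^v_{R_\nu}\big\|_2^2
=\big\|P_{j_n}^{\theta v}g^v_{(\Delta_n+R_\nu)\setminus R_\nu}\big\|_2^2
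\le\sum_{\lambda\in Z_n}\|g_\lambda\|_2^2,\qquad n\ge\nu .
\]
The right-hand sides sum over all $n$ to at most $C_0\|g\|_2^2$. Hence $\|Q_\nu^vg^v_{R_\nu}\|_2\to0$ as $\nu\to\infty$, uniformly in $v$. Finally,
\[
\|h-g^v_{R_\nu}\|_2^2=\sum_{\lambda\in R_\infty}|1-v(\lambda)|^2\|g_\lambda\|_2^2+\sum_{\lambda\in R_\nu\setminus R_\infty}\|g_\lambda\|_2^2 .
\]
This tends to $0$ as $v\to u$ and $\nu\to\infty$. Thus $p(h)=0$.
\end{proof}

\begin{corollary}\label{cor:onb}
If no admissible pair has index $q\ge2$, then $t_\alpha=\delta_{\alpha,0}$ a.e.\ for all $\alpha$.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:summable} and Propositions~\ref{prop:averaging} and~\ref{prop:tail} give $\sum_jw_j=|K|$ a.e.\ on $G$. The series converges in $L^1(G)$. Comparing Fourier coefficients by means of \eqref{eq:wj} yields
\[
\int_{K\cap(K-\alpha)}t_\alpha=\delta_{\alpha,0}\,|K|\qquad\text{for all compact }K\subset\CalO .
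\]
For $\alpha=0$ this gives $t_0=1$. For $\alpha\ne0$, take $K=K_0\cup(K_0+\alpha)$, where $K_0\subset\CalO\cap(\CalO-\alpha)$ is compact and has diameter less than $|\alpha|$. Then $\int_{K_0}t_\alpha=0$ for all such $K_0$, so $t_\alpha=0$ a.e.
\end{proof}

\subsection{Frames with rational dilations}
For frames, rationality takes over the role of orthogonality.

\begin{proposition}\label{prop:frames}
Let $A$ be rational, and suppose that no admissible pair has index $q\ge2$. Then every frame \eqref{eq:system} with bounds $c_-,c_+$ satisfies \eqref{eq:calderon}.
\end{proposition}

\begin{proof}
Here $k_0=1$ and $X=\Lambda_\Q$. The two rays are $J_+=\{j\ge0\}$ and $J_-=\{j<0\}$. The functions $F_\pm=\sum_{j\in J_\pm}w_j$ are bounded and lower semicontinuous. By \eqref{eq:mean}, it suffices to show that $\int_G(F_++F_-)\ge c_-|K|$.

Let $F_\pm^*(\theta)=\inf_{O\ni\theta}\sup_OF_\pm$ be the upper semicontinuous envelopes. The lower frame bound gives $F_++F_-\ge c_-|K|$ on $\iota(\R^d)$. Hence $F_+^*+F_-^*\ge c_-|K|$ everywhere.

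\step1 \emph{Separating the rays.}
The function $F_\pm^*$ is invariant under the annihilator $H_\pm$ of $\CalN_{\pm1}$. Put $H=H_+H_-$ and
\[
a_\pm(\theta)=\inf_{h\in H}F_\pm^*(\theta h).
\]
For any $h,h'\in H$, the cosets $hH_+$ and $h'H_-$ meet. Therefore $a_++a_-\ge c_-|K|$.

The functions $a_\pm$ are continuous. Indeed, the Bessel bound gives
\[
|F_\pm(\theta\iota(x))-F_\pm(\theta)|\le2c_+|K|^{1/2}\,\|M_x\one_K-\one_K\|_2
\]
for all $\theta$, and this estimate passes to $F^*_\pm$ and to $a_\pm$. So $a_\pm\circ\iota$ is continuous. Moreover, $a_\pm$ is a function on $G/H$, the dual group of $\CalN_1\cap\CalN_{-1}$. By Lemma~\ref{lem:overlap}, $\iota$ identifies this group with the torus $\R^d/(\CalN_1\cap\CalN_{-1})^*$.

\step2 \emph{Averaging over one ray.}
We show that $\int_GF_+\ge\int_Ga_+$. The function $\omega=F_+^*-F_+$ is upper semicontinuous. It does not change if finitely many terms $w_j$ are removed from $F_+$. It is therefore invariant under the annihilator of $B^n\CalN_1$, for every $n\ge0$. The union of these annihilators is a dense subgroup of the annihilator of $\CalN_1^\infty$, which contains $G_{J_+}$. Upper semicontinuity now gives $\omega(\theta u)\ge\omega(\theta)$ for all $\theta\in G$ and $u\in G_{J_+}$. Since $G_{J_+}$ is a group, equality holds.

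For $\eps>0$, the set $\{\omega<\eps\}$ is dense: it contains each point of an open set $O$ at which $F_+>\sup_OF_+-\eps$. For $\theta$ in this dense set,
\[
\int_{G_{J_+}}F_+(\theta u)\,du\ge\int_{G_{J_+}}a_+(\theta u)\,du-\eps .
\]
Both sides are continuous in $\theta$, by Lemma~\ref{lem:summable} and Step 1. The inequality thus holds on all of $G$. Integrating it and letting $\eps\to0$ proves the claim. The same argument gives $\int_GF_-\ge\int_Ga_-$, and adding the two estimates finishes the proof.
\end{proof}

\section{Construction of orthonormal wavelets}\label{sec:construction}

A wavelet set for $(\bar T,\bar\Lambda)$ meets almost every orbit once. We replace it by a fundamental domain of $\bar\Lambda$ that meets the orbits infinitely often. Infinitely many scales are then available on each coset of $V$, and a greedy procedure makes them complete.

\begin{proposition}\label{prop:construction}
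If $(k,\Lambda')$ is admissible and has index $q\ge2$, then there is an orthonormal wavelet for $(A,\Gamma)$ with $\operatorname{ess\,inf}t_0=0$.
\end{proposition}

\begin{proof}
We use the notation $T,V,\pi,\bar T,\bar\Lambda$ of Lemma~\ref{lem:quotient}. Note that $\Lambda'\ne\{0\}$ and $|\det\bar T|>1$. Tilings and identities between sets are understood up to null sets.

\step1 \emph{Passing from $B$ to $T$.}
Since $|\det\bar T|>1$, the matrix $B$ has an eigenvalue off the unit circle. With $\ell$ and $b$ from \eqref{eq:ell}, put
\[
\Omega=\big\{\xi\in\CalO:\lfloor\log_b|\ell(\xi)|\rfloor\in k\Z\big\},\qquad\bar\Omega=\pi(\Omega).
\]
Then $T\Omega=\Omega$, and the sets $B^r\Omega$, $0\le r<|k|$, tile $\R^d$.

If $\ell(\alpha)\ne0$ and $\xi\in\R^d$, then $\log|\ell(\xi+n\alpha)|$ tends to infinity with increments tending to $0$. Hence $\xi+n\alpha\in\Omega$ for infinitely many $n\in\N$. It follows that every coset of $\bar\Lambda$ meets $\bar\Omega$, and that
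\begin{equation}\label{eq:infinite}
\#\big((\xi+\Lambda')\cap\Omega\big)=\infty\qquad\text{for all }\xi\in\pi^{-1}(\bar\Omega).
\end{equation}
For \eqref{eq:infinite}, either $\ell(\alpha)\ne0$ for some $\alpha\in\Lambda'$, in which case $\bar\Omega=V^\perp$, or $\ell$ vanishes on $V$, in which case $\Omega=\pi^{-1}(\bar\Omega)$.

\step2 \emph{A fundamental domain in $V^\perp$.}
By Lemma~\ref{lem:quotient} and Theorem~\ref{thm:BS}, there is a wavelet set $E$ for $(\bar T,\bar\Lambda)$. Let $E_m=M_m^{-1}E$ for $m\ge1$, with $M_m\in\N$ to be chosen. Each $E_m$ meets almost every $\bar T$-orbit exactly once, and its $\bar\Lambda$-translates are disjoint.

The map
\[
Z\mapsto\mu_m(Z)=\Big|E\cap\bigcup_{n\in\Z}\bar T^nZ\Big|
\]
is a finite, absolutely continuous measure on $E_m$. So there is $\eps_m>0$ such that $|Z|<\eps_m$ implies $\mu_m(Z)<2^{-m}$. Choose the integers $M_m$ inductively so that $|E_{m'}|<2^{-m'}\eps_m$ whenever $m'>m$. The sets
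\[
Z_m=E_m\cap\bigcup_{m'>m}(E_{m'}+\bar\Lambda)
\]
satisfy $|Z_m|\le\sum_{m'>m}|E_{m'}|<\eps_m$. By the Borel--Cantelli lemma, almost every orbit meets only finitely many of them.

Put $E_m'=(E_m\setminus Z_m)\cap\bar\Omega$. Almost every orbit in $\bar\Omega$ meets $E_m'$ for all large $m$, and the sets $E_m'+\lambda$, with $m\ge1$ and $\lambda\in\bar\Lambda$, are pairwise disjoint. By Step 1, there is a measurable set $E_0'\subset\bar\Omega$ consisting of one point from each coset of $\bar\Lambda$ that misses all these sets. Then $\bar E=\bigcup_{m\ge0}E'_m\subset\bar\Omega$ is a fundamental domain of $\bar\Lambda$.

\step3 \emph{Lifting to $\R^d$.}
Let $e=[\Lambda\cap V:\Lambda']$. Partition $\R^d$ into measurable $\Lambda'$-periodic sets $C_1,\dots,C_e$, each of which meets every coset of $\Lambda\cap V$ in exactly one coset of $\Lambda'$. For any sequence $(s_m)_{m\ge0}$ in $\{1,\dots,e\}$, the set
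\[
\Sigma=\bigcup_{m\ge0}\big(\pi^{-1}(E_m')\cap C_{s_m}\big)
\]
meets almost every coset of $\Lambda$ in exactly one coset of $\Lambda'$.

Choose the $s_m$ independently and uniformly at random. For almost every $\xi\in\pi^{-1}(\bar\Omega)$ and all large $m$, the $T$-orbit of $\xi$ has a point in $\pi^{-1}(E_m')$. This point lies in $\Sigma$ with probability $1/e$, independently for different $m$. By the second Borel--Cantelli lemma and Fubini's theorem, we can fix $(s_m)$ so that almost every $T$-orbit in $\pi^{-1}(\bar\Omega)$ meets $\Sigma$ infinitely often.

Since $\sum_{n\ge0}|\bar T^{-n}\bar E|<\infty$, almost every $\bar T$-orbit in $\bar\Omega$ has a last point in $\bar E$. Hence the $T$-dilates of
\[
Y=\pi^{-1}\Big(\bar E\setminus\bigcup_{n\ge1}\bar T^{-n}\bar E\Big)
\]
tile $\pi^{-1}(\bar\Omega)$, and $\Sigma\subset\bigcup_{n\ge0}T^{-n}Y$. For $n\ge0$, put
\[
\Omega_0=Y\cap\Omega,\qquad\Sigma_n=Y\cap T^n\Sigma,\qquad\Lambda'_n=T^n\Lambda' .
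\]
The groups $\Lambda_n'$ increase with $n$, and we have established the following properties.
\begin{enumerate}
\item[(P1)] The sets $B^j\Omega_0$, $j\in\Z$, tile $\R^d$.
\item[(P2)] $\Sigma_n$ is $\Lambda_n'$-periodic, and the sets $T^{-n}\Sigma_n$, $n\ge0$, partition $\Sigma$.
\item[(P3)] Almost every point of $\Omega_0$ lies in infinitely many $\Sigma_n$.
\end{enumerate}
In particular, $\Sigma_n/\Lambda'_n$ has finite measure.

\step4 \emph{An orthogonal decomposition of $L^2(\Omega_0)$.}
We construct functions $g_n\in L^2(\Omega_0)$, $n\ge0$, with
\begin{equation}\label{eq:gn}
[g_n,g_n]_{\Lambda'_n}=\one_{\Sigma_n},
\end{equation}
such that $L^2(\Omega_0)$ is the orthogonal sum of the closed subspaces
\[
H_n=\{mg_n\in L^2(\R^d):m\text{ is measurable and $\Lambda_n'$-periodic}\}.
\]
Suppose that $g_0,\dots,g_{n-1}$ have been chosen. The orthogonal complement of $H_0,\dots,H_{n-1}$ in $L^2(\Omega_0)$ is
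\[
K_n=\{h\in L^2(\Omega_0):[h,g_i]_{\Lambda'_i}=0\text{ a.e.\ for all }i<n\}.
\]
Since $\Lambda'_i\subset\Lambda'_n$, these conditions are preserved under multiplication by $\Lambda'_n$-periodic functions.

There is $\tilde g_n\in K_n$ that satisfies \eqref{eq:gn}. Indeed, on a coset of $\Lambda'_n$ in $\Sigma_n$, the conditions defining $K_n$ are $D=\sum_{i<n}q^{n-i}$ homogeneous linear equations. By \eqref{eq:infinite}, the coset has infinitely many points in $\Omega_0$. Using a fundamental domain and an enumeration of $\Lambda_n'$, select the first $D+1$ of them, and take a solution of norm one supported there. This can be done measurably, by normalizing the first nonzero column of the orthogonal projection onto the solution space.

Given $h\in K_n$, define
\[
g_n=\begin{cases}
h\,[h,h]_{\Lambda_n'}^{-1/2}&\text{on }\Sigma_n\cap\{[h,h]_{\Lambda'_n}>0\},\\
\tilde g_n&\text{elsewhere}.
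\end{cases}
\]
Then \eqref{eq:gn} holds, and
\[
H_n\subset K_n,\qquad\one_{\Sigma_n}h\in H_n,\qquad(1-\one_{\Sigma_n})h\in K_{n+1}.
\]
Repeat this at level $n+1$ with $(1-\one_{\Sigma_n})h$ in place of $h$, and so on. After level $n'$, the distance from $h$ to $H_n\oplus\dots\oplus H_{n'}$ is at most the $L^2$ norm of $h$ outside $\Sigma_n\cup\dots\cup\Sigma_{n'}$. By (P3), this tends to $0$ as $n'\to\infty$.

Now let $(f_\nu)_{\nu\in\N}$ be dense in $L^2(\Omega_0)$. At stage $\nu$, let $n$ be the first unused level, and let $h$ be the projection of $f_\nu$ onto $K_n$. Run the procedure, for at least one level, until the distance is less than $1/\nu$. This defines all $g_n$ and gives $\bigoplus_nH_n=L^2(\Omega_0)$.

\step5 \emph{The wavelet.}
Put $\varphi=\sum_{n\ge0}g_n\circ T^n$ and $\widehat\psi=|\Gamma|^{1/2}\varphi$. By (P2) and \eqref{eq:gn}, the terms are supported on disjoint $\Lambda'$-periodic sets, and $[\varphi,\varphi]_{\Lambda'}=\one_\Sigma$.

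The set $\Sigma$ meets almost every coset of $\Lambda$ in one coset of $\Lambda'$. Hence $[\varphi,\varphi]_\Lambda=1$, and every $\Lambda'$-periodic function agrees on $\Sigma$ with a $\Lambda$-periodic one. The space \eqref{eq:W} and its dilates are therefore
\[
W=\bigoplus_{n\ge0}H_n\circ B^{kn},\qquad W\circ B^{-j}=\bigoplus_{n\ge0}H_n\circ B^{kn-j}.
\]
By (P1) and Step 4, $L^2(\R^d)$ is the orthogonal sum of the spaces $H_n\circ B^i$, with $n\ge0$ and $i\in\Z$. Each of them occurs above for exactly one $j$. Thus $\psi$ is an orthonormal wavelet.

\step6 \emph{The Calder\'on sum.}
By (P1), $t_0=\sum_n|g_n|^2$ on $\Omega_0$. Let $|\Lambda'|$ be the covolume of $\Lambda'$ in $V$. For almost every coset $\xi+V\subset Y$, \eqref{eq:gn} gives
\[
\int_{(\xi+V)\cap\Omega_0}t_0\le\sum_{n\ge0}q^{-n}|\Lambda'|<\infty .
\]
By \eqref{eq:infinite}, the domain of integration has infinite measure in $\xi+V$. Hence $\operatorname{ess\,inf}t_0=0$.
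\end{proof}

\section{Main results and examples}\label{sec:final}

\subsection{Proofs of Theorems~\ref{thm:existence} and~\ref{thm:calderon}}\label{sec:proofs}
Theorem~\ref{thm:calderon}(a) consists of Corollary~\ref{cor:onb} and Proposition~\ref{prop:frames}. Part (b) is Proposition~\ref{prop:construction}.

In Theorem~\ref{thm:existence}, the implications (i)$\Rightarrow$(ii)$\Rightarrow$(iv) are trivial. Assume (ii), or assume (iv) with $A$ rational. If no admissible pair has index $q\ge2$, then Theorem~\ref{thm:calderon}(a) and Lemma~\ref{lem:calderon-set} provide one of index $1$. So (iii) holds.

Conversely, let $(k,\Lambda')$ be admissible. If $q\ge2$, then (i) follows from Proposition~\ref{prop:construction}. If $q=1$, let $B'=B^{k/|k|}$. Then $|\det B'|>1$, and $\sum_{j\ge1}1/N(B'^j\Lambda)$ diverges because it contains the series in \eqref{eq:admissible}. Theorem~\ref{thm:BS} gives a wavelet set, and (i) follows. \hfill$\square$

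\begin{remark}
The proof of Lemma~\ref{lem:summable} involves only the two pairs from Lemma~\ref{lem:krull}. To decide (iii), it is thus enough to test these two pairs and $(\pm1,\{0\})$.
\end{remark}

\subsection{Examples}\label{sec:examples}
An admissible pair of index $q\ge2$ has $|\det(T|_V)|<1<|\det\bar T|$. It can therefore exist only if $A$ has eigenvalues both inside and outside the unit circle. For all other dilations, the Calder\'on formula holds for every lattice and every orthonormal wavelet.

In the plane, the remaining case has a simple description.

\begin{corollary}
Let $d=2$. An orthonormal wavelet that violates the Calder\'on formula exists if and only if both of the following hold.
\begin{enumerate}
\item[(i)] The eigenvalues of $B$ satisfy $|\beta_1|>1>|\beta_2|$.
\item[(ii)] $\Lambda$ contains an eigenvector of $B$ whose eigenvalue $\beta$ satisfies $\beta^{m}\in\Z$ for some integer $m\ne0$.
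\end{enumerate}
In all other cases, an orthonormal wavelet exists if and only if a wavelet set does.
\end{corollary}

\begin{proof}
In an admissible pair of index $q\ge2$, the group $\Lambda'=\Z\lambda$ has rank one, and $B^k\lambda=\pm\lambda/q$. The other eigenvalue of $B^k$ has modulus greater than $1$. So (i) holds, $\lambda$ is an eigenvector of $B$, and (ii) holds with $m=-k$.

Conversely, let $\lambda$ be as in (ii), and assume (i). Then $(-m,\Z\lambda)$ is nested, with index $|\beta^m|\ge2$. The map $\bar T$ is an expansion of a line, so $N(\bar T^n\bar\Lambda)$ is bounded. The pair is admissible by Lemma~\ref{lem:quotient}. The claims now follow from Theorem~\ref{thm:calderon}, Lemma~\ref{lem:calderon-set} and Theorem~\ref{thm:BS}.
\end{proof}

\begin{corollary}
Let $\Gamma=\Z^d$ and $A=\operatorname{diag}(a_1,\dots,a_d)$. An orthonormal wavelet exists if and only if there is an integer $k\ne0$ such that $|a_i^k|>1$ for at least one $i$, and $a_i^{-k}\in\Z$ whenever $|a_i^k|<1$. If all $a_i$ are rational, the same condition characterizes the existence of a wavelet frame.
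\end{corollary}

\begin{proof}
For $k\neq0$, let $I=\{i:|a_i^k|<1\}$ and $q_0=\prod_{i\in I}|a_i|^{-k}$. Then $N(B^{kn}\Z^d)\asymp q_0^n$. Also, $q_0|\det A|^k>1$ if and only if $|a_i^k|>1$ for some $i$. Under the stated condition, $(k,\Z^I)$ is nested of index $q_0$, and hence admissible.

Conversely, let $(k,\Lambda')$ be admissible of index $q$. Let $I'$ be the set of coordinates that do not vanish identically on $\Lambda'$. For $i\in I'$, the $i$-th coordinates of $\Lambda'$ form a nonzero subgroup of $\Z$ that is stable under multiplication by $a_i^{-k}$. Hence $a_i^{-k}\in\Z$. Since $V\subset\R^{I'}$ is invariant,
\[
q\le\prod_{i\in I'}|a_i|^{-k}\le q_0 .
\]
The divergence in \eqref{eq:admissible} forces $q=q_0$. Thus $I\subset I'$ and $q_0|\det A|^k>1$, which is the stated condition. Theorem~\ref{thm:existence} completes the proof.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:recurrence}}\label{app:recurrence}

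We use the following theorem of Schmidt \cite{Sch}. Let $u_n=\sum_{i=1}^sp_i(n)\beta_i^n$ for $n\in\Z$, where $s\ge1$, the $p_i$ are nonzero complex polynomials, and the $\beta_i$ are nonzero complex numbers. Suppose that no quotient $\beta_i/\beta_{i'}$ with $i\ne i'$ is a root of unity. Then the number of $n\in\Z$ with $u_n=0$ is bounded in terms of the order $\sum_i(1+\deg p_i)$ alone.

Choose a basis of $\Lambda$, so that $\Lambda_\Q=\Q^d$. Let $F$ be the field generated by the entries of $B$ in this basis.

\step1 \emph{There is a finite set $\mathcal E$ of embeddings $F\to\CC$ whose common fixed points are exactly the rational numbers.}
Let $x_1,\dots,x_s$ be a transcendence basis of $F$ over $\Q$, and let $y_1,\dots,y_s\in\CC$ be algebraically independent over $F$. Extend $x_i\mapsto y_i$ to an embedding $\sigma_0$ of $F$. An element of $F$ fixed by $\sigma_0$ is algebraic over $\Q(y_1,\dots,y_s)$, and hence over $\Q$. Since $F$ is finitely generated, its algebraic elements form a number field. Let $\mathcal E$ consist of $\sigma_0$ and of one extension to $F$ of each embedding of this number field.

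\step2 \emph{Counting returns.}
Consider the eigenvalues of $B$ and of all $\sigma(B)$, $\sigma\in\mathcal E$. Choose $k_0$ divisible by the order of every root of unity that is a quotient of two of them.

Let $\lambda\in\Q^d$, and suppose that $B^{k_0n}\lambda\notin\Q^d$ for some $n$. By Step 1, there are $\sigma\in\mathcal E$ and a coordinate $u_n$ of
\[
B^{k_0n}\lambda-\sigma(B)^{k_0n}\lambda
\]
that does not vanish identically in $n$. This sequence has order at most $2d$, and it satisfies the hypothesis of Schmidt's theorem by the choice of $k_0$. It vanishes whenever $B^{k_0n}\lambda\in\Q^d$. The number of such $n$ is therefore bounded independently of $\lambda$. \hfill$\square$

\section{Proof of Proposition~\ref{prop:averaging}}\label{app:averaging}

Let $m=\#\CalJ$. For $\CalS\subset\CalJ$, put $\sigma_\CalS=\max_{J\notin\CalS}\tau_J$, with $\sigma_\CalJ=0$. Define $D_0=m$ and $D_s=D_{s-1}^s+m$. We prove by induction on $s=\#\CalS$ that
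\begin{equation}\label{eq:induction}
z\le D_s\,\sigma_\CalS\qquad\text{a.e.}
\end{equation}
The case $\CalS=\CalJ$ is the assertion.

\step1 \emph{Localization.}
Suppose that an open set $O\subset G$, an integer $n$ and a number $\eta>0$ satisfy
\begin{equation}\label{eq:controlled}
\sum_{j\in J,\ |j|\ge n}w_j\le\eta\quad\text{on }O,\qquad\text{for all }J\notin\CalS .
\end{equation}
It suffices to deduce that $z\le D_s\eta$ a.e.\ on $O$. Indeed, fix a countable base of the topology. For every $\theta$ and every rational $\eta>\sigma_\CalS(\theta)$, condition \eqref{eq:controlled} holds for some $n$ and some basic neighborhood $O$ of $\theta$. Only countably many triples $(O,n,\eta)$ arise in this way.

Assume \eqref{eq:controlled}. Then $\sigma_\CalS\le\eta$ on $O$. Let $I$ be the set of all $j$ such that $|j|<n$ or $j\in\bigcup_{J\in\CalS}J$, and put $\tilde z=c-\sum_{j\in I}w_j$. Then
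\begin{equation}\label{eq:ztilde}
z\le\tilde z\le z+m\eta\qquad\text{on }O .
\end{equation}
If $s=0$, then $\tilde z$ is continuous and at most $m\eta$ on a dense subset of $O$. Hence $z\le m\eta$ on $O$, which starts the induction.

\step2 \emph{Propagation along the subgroups.}
Let $\CalS=\{J_1,\dots,J_s\}$ with $s\ge1$, and write $G_i=G_{J_i}$. By the induction hypothesis, there is a Borel null set $Z$ outside which \eqref{eq:induction} holds for each of the sets $\CalS\setminus\{J_i\}$. Together with \eqref{eq:tail}, this gives
\begin{equation}\label{eq:propagate}
z(\theta u)\le D_{s-1}\max\{z(\theta),\eta\}\qquad\text{whenever }u\in G_i\text{ and }\theta u\in O\setminus Z .
\end{equation}

Let $O'$ be an open set whose closure lies in $O$. Let $U$ be an open neighborhood of the identity with $O'U^s\subset O$. Denote by $\mu_i$ the normalized restriction to $U$ of the Haar measure of $G_i$, and define
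\[
\mathcal A_Uh(\theta)=\int h(\theta u_1\cdots u_s)\,d\mu_1(u_1)\cdots d\mu_s(u_s).
\]
By Fubini's theorem, for almost every $\theta$ and almost every $(u_1,\dots,u_s)$, none of the points $\theta u_1\cdots u_i$ lies in $Z$. Applying \eqref{eq:propagate} $s$ times, we obtain
\[
\mathcal A_Uz(\theta)\le D_{s-1}^s\,\eta\qquad\text{for almost every }\theta\in O'\cap\{z<\eta\}.
\]
The function $z$ is upper semicontinuous and vanishes on a dense set, so $\{z<\eta\}$ is open and dense. By \eqref{eq:ztilde}, it follows that $\mathcal A_U\tilde z\le D_s\eta$ on a dense subset of $O'$.

\step3 \emph{Passage to the limit.}
The measure $\mu_i$ is bounded by a multiple of the Haar measure of $G_i$. Hence \eqref{eq:summable} shows that $\sum_{j\in J_i}\mathcal A_Uw_j$ converges uniformly for each $i$. Thus $\mathcal A_U\tilde z$ is continuous, and
\[
\mathcal A_Uz\le\mathcal A_U\tilde z\le D_s\eta\qquad\text{everywhere on }O'.
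\]
As $U$ shrinks to the identity, $\mathcal A_Uz\to z$ in $L^1(G)$, because translation is continuous in $L^1(G)$. Therefore $z\le D_s\eta$ a.e.\ on $O'$. Countably many such sets $O'$ cover $O$, which completes the induction. \hfill$\square$

\end{document}
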